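# Rough waves with several speeds in $3D$: the optimal Sobolev exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the optimal Sobolev exponent for quasilinear wave systems on $\mathbb R^{1+3}$ whose waves travel at separated speeds. The systems may be fully coupled at top order, they may have any number of speeds, and their characteristic cones need not be quadratic. We prove that the time of classical existence is controlled by the $H^N\times H^{N-1}$ norm of the data whenever
$$N>N_*:=\frac{1+\sqrt{57}}{4}=2.137\ldots$$
No part of the data is assumed to be smoother than the rest. We also prove that $N_*$ cannot be lowered. For every isotropic elastic material satisfying two explicit nondegeneracy conditions, the displacement undergoes norm inflation in $H^{N+1}$ for all $2<N<N_*$. In particular, the threshold for generic compressible neo-Hookean materials is $H^{(5+\sqrt{57})/4}$. The proofs have three ingredients: **i)** an interaction estimate for waves with different ray velocities; **ii)** Strichartz estimates in which the coefficients are regularized differently for each direction of propagation; and **iii)** solutions in which shear waves form a waveguide for a pressure pulse.

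## 1. Introduction and overview of the main results

The subject of this paper is the Cauchy problem for quasilinear wave systems in three spatial dimensions:
$$\partial_t^2\Psi-2B^j(\Psi)\partial_j\partial_t\Psi-A^{jk}(\Psi)\partial_j\partial_k\Psi=\mathscr Q(\Psi)[\boldsymbol\partial\Psi,\boldsymbol\partial\Psi].\tag{1.1}$$
Here $\Psi$ takes values in an open set $\mathcal O\subset\mathbb R^d$ containing $0$, the real matrices $A^{jk},B^j$ depend smoothly on $\Psi$, and $\mathscr Q$ is quadratic in $\boldsymbol\partial\Psi$ with smooth coefficients. We write $\nabla$ for spatial derivatives and $\boldsymbol\partial$ for spacetime derivatives, and we sum repeated indices. The guiding example is the equation for the displacement of a hyperelastic body with stored energy $W(F)$:
$$\partial_t^2u_i=\partial_j\Big[\frac{\partial W}{\partial F_{ij}}(I+\nabla u)\Big]=C_{ij,kl}(\nabla u)\,\partial_j\partial_lu_k .\tag{1.2}$$
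One spatial derivative turns (1.2) into a system of the form (1.1) for $\Psi=\nabla u$.

When (1.1) is governed by a single Lorentzian metric, data in $H^N\times H^{N-1}$ with $N>2$ suffice [ST2], and $N=2$ does not [Li]. Disconzi, Luo, Mazzone and Speck [DLMS] reached the same exponent for a system with two speeds, the compressible Euler equations, by assuming that the slower part of the flow is smoother. An, Chen and Yu [ACYu] did so for a class of elastic materials, again with a smoother slow part. We determine what happens when all the waves are equally rough.

**Theorem 1.1** (Heuristic version). *For quasilinear wave systems with separated speeds in $3D$, the $H^N$ norm of the data controls the solution for a short time if $N>N_*$. This fails for nonlinear elasticity if $N<N_*$.*

Three aspects of the result deserve mention.

- It needs no decoupling or triangular structure. Every wave may enter the principal symbol of every other wave.
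- The exponent $N_*$ lies strictly between the single-speed exponent $2$ and the exponent $13/6$ given by linear Strichartz estimates. In particular, isotropic elasticity is generically ill-posed in $H^{3+}$.
- The positive half uses neither an eikonal function nor Raychaudhuri's equation. This is why the cones need not come from metrics.

### 1.1. The systems under study

In the variables $(|D|\Psi,\partial_t\Psi)$, the principal part of (1.1) is $D_t+\mathcal A(\Psi,D)$, where $D_t=-i\partial_t$ and
$$\mathcal A(\Psi,\xi)=\begin{pmatrix}0&i|\xi|\\-i|\xi|^{-1}A^{jk}\xi_j\xi_k&-2B^j\xi_j\end{pmatrix}.$$

**Definition 1.2.** The system (1.1) has *separated speeds* if the following hold on $\mathcal O\times(\mathbb R^3\setminus0)$.

- **(H1)** $\mathcal A=\sum_Ja_J\pi_J$, where the eigenvalues $a_J(\Psi,\xi)$ are real, smooth and pairwise distinct, and the $\pi_J$ are the smooth spectral projections.
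- **(H2)** Each Hessian $\nabla_\xi^2a_J$ has rank two.
- **(H3)** The ray velocities $V_J:=\nabla_\xi a_J$ satisfy $V_J(\Psi,\xi)=V_K(\Psi,\eta)$ only if $\xi\times\eta=0$.

Condition (H3) says that plane waves with different normals never share a ray. Here are three examples.

**(a)** Any system with $B^j(0)=0$ and $A^{jk}(0)\xi_j\xi_k=|\xi|^2\operatorname{diag}(c_1^2,\dots,c_d^2)$, where the $c_I>0$ are distinct and $\mathcal O$ is small. The nonlinear terms are arbitrary.

**(b)** Diagonal systems in which each unknown is governed by one of finitely many Lorentzian metrics with strictly nested null cones.

**(c)** The compressible neo-Hookean materials, which belong to Hadamard's class [J]:
$$W(F)=\tfrac12c^2|F|^2+f(\det F),\qquad c>0,\quad f''>0,\tag{1.3}$$
with $\mathcal O=\{\det(I+\Psi)>0\}$. The matrix $C_{ij,kl}\xi_j\xi_l$ has the double eigenvalue $c^2|\xi|^2$ and the simple eigenvalue $c^2|\xi|^2+f''(\det F)|(\operatorname{cof}F)\xi|^2$. The ray velocities lie on a sphere and on an ellipsoid strictly enclosing it.

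### 1.2. Statement of the main results

"Smooth" will mean that a function and all its derivatives are square integrable in space. Set
$$\mathcal E_N(t):=\|\Psi(t)\|_{H^N}+\|\partial_t\Psi(t)\|_{H^{N-1}}.$$

**Theorem 1.3** (Control of the time of classical existence). *Assume that (1.1) has separated speeds. Let $N>N_*$, let $D>0$, and let $\mathfrak K\subset\mathcal O$ be compact. There are $T,C>0$, depending only on $N$, $D$, $\mathfrak K$ and the system, with the following property. If smooth data satisfy $\mathcal E_N(0)\le D$ and $\Psi(0,\mathbb R^3)\subset\mathfrak K$, then the solution exists and is smooth on $[0,T]$, and*
$$\sup_{0\le t\le T}\mathcal E_N(t)\le C\,\mathcal E_N(0),\qquad\|\boldsymbol\partial\Psi\|_{L^2([0,T])L^\infty_x}\le1 .$$

For the converse, let $W$ be smooth near $I$, isotropic and frame-indifferent. After rescaling time, we assume that the linearization of (1.2) at $u=0$ is
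$$\mathcal L_0u:=\partial_t^2u-c^2\Delta u-(1-c^2)\nabla\operatorname{div}u,\qquad0<c<1 .$$
Since $W(RFR^T)=W(F)$ for orthogonal $R$, there are constants $\mathsf g,\mathsf g'$ with
$$C_{33,33}(\nabla u)=1+\mathsf g\,\partial_3u_3+\mathsf g'(\partial_1u_1+\partial_2u_2)+O(|\nabla u|^2).\tag{1.4}$$
The condition $\mathsf g\ne0$ is genuine nonlinearity of the pressure waves. The condition $\mathsf g\ne\mathsf g'$ says that a volume-preserving strain changes their speed.

**Theorem 1.4** (Norm inflation). *Assume that $\mathsf g\ne0$ and $\mathsf g\ne\mathsf g'$. Let $2<N<N_*$ and $\eta,T\in(0,1)$. Then (1.2) has a smooth solution on $[0,T]$ with*
$$\|u(0)\|_{H^{N+1}}+\|\partial_tu(0)\|_{H^N}\le\eta,\qquad\|\partial_tu(T)\|_{H^N}\ge\eta^{-1}.$$

For (1.3) one computes $\mathsf g=f'''(1)$ and $\mathsf g'-\mathsf g=2f''(1)>0$. Both theorems therefore apply.

**Corollary 1.5.** *For the materials (1.3) with $f'''(1)\neq0$, the $H^s\times H^{s-1}$ norm of $(u,\partial_tu)$ obeys a short-time a priori bound if $s>(5+\sqrt{57})/4$. It obeys no such bound if $3<s<(5+\sqrt{57})/4$.*

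**Remark 1.6** (What is not proved). The endpoint $N=N_*$ remains open. For a general isotropic material the two shear speeds split under strain, so (H1) fails and only Theorem 1.4 applies. Theorem 1.4 does not assert that a shock forms. Like the main theorem of [DLMS], Theorem 1.3 is an a priori estimate for smooth solutions. It yields solutions for rough data by compactness, but we do not discuss uniqueness or continuous dependence at that level.

### 1.3. Connections with prior work

Energy methods require $N>5/2$ [HKM]. For a single metric, the exponent was lowered by Bahouri–Chemin [BC1], Tataru [Ta] and Klainerman–Rodnianski [KR], and then to $N>2$ by Smith–Tataru [ST2]; see also [W1]. Tataru's result, $N>13/6$, rests on linear estimates, so it also covers diagonal systems with several metrics. Those linear estimates are optimal for prescribed coefficients [SS, ST1]. The later improvements use the fact that the metric solves its own wave equation, and this fails when there are several speeds.

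For the compressible Euler equations, the assumptions of [DLMS] on the vorticity were weakened in [W2, AZ]. For elasticity, An, Chen and Yin [ACY] proved ill-posedness in $H^3$. The positive result of [ACYu] concerns materials for which the curl of the displacement decouples, and it places the divergence part in $H^{3+}$ and the curl part in $H^{4+}$.

We borrow the following ideas.

- Frequency-dependent partitions of the time interval go back to [BC1, Ta].
- Transversality between waves of different speeds is used in [DLMS, ACYu].
- The functional in Section 5 is a phase space version of the interaction Morawetz functional of [CKSTT]. Ifrim and Tataru [IT] use such functionals in quasilinear problems, and microlocal bilinear estimates for quasilinear waves appear in [BC2].
- The propagation of coherent states in Section 6 follows [KT, MMT].
- Trapping by a waveguide is the mechanism of the linear counterexamples [SS, ST1]. Here the waveguide must itself solve the equations.
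- Section 7 uses the lens transformation [Ni] and Gaussian beams [Ra].

### 1.4. Paper outline

Section 2 explains the exponent heuristically. Section 3 fixes notation and the bootstrap assumption. Section 4 reduces Theorem 1.3 to a frequency-localized Strichartz estimate, which is proved in Sections 5 and 6. Section 7 proves Theorem 1.4 and does not use Sections 4–6.

## 2. A model problem

This section is motivation and is not used in the proofs.

Let a pulse of frequency $\lambda$ travel along the $x_3$-axis with speed $1$, and let its speed be perturbed by a wave of frequency $\mu$ and speed $c<1$. The slow wave keeps pace with the pulse if its normal makes the Cherenkov angle $\arccos c$ with the axis. A superposition of such waves with unit $H^N$ norm can surround the pulse, for a unit time, by a well of width $\mu^{-1}$ and depth $\mu^{1-N}$. The well traps the pulse if its depth exceeds $\mu^2/\lambda^2$.

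A trapped pulse of dimensions $\mu^{-1}\times\mu^{-1}\times\lambda^{-1}$ and unit gradient has $H^N$ norm $\lambda^{N-3/2}\mu^{-1}$. Both waves can be small in $H^N$ exactly when
$$(N-\tfrac32)(N+1)<2,\qquad\text{that is, }N<N_* .$$

To show that nothing worse happens, one must bound the rate at which the coefficients refocus a wave. The linear theory does this through Strichartz norms of the coefficients. These norms already carry a loss, and the resulting feedback stops at $13/6$.

We avoid the feedback as follows. Only derivatives of the coefficients *transverse* to a wave can refocus it. By (H3), the part of the coefficients with large transverse derivatives moves with a different velocity, so it meets the wave only briefly.

## 3. Symbols, parameters, and the bootstrap assumption

### 3.1. Littlewood–Paley projections and symbols

For dyadic $\nu$, let $P_\nu$ be the usual projection to $\nu/2\le|\xi|\le2\nu$, and put $\Psi_{\le r}=\sum_{\nu\le r}P_\nu\Psi$. The symbol $\|\cdot\|$ denotes the norm of $L^2(\mathbb R^3)$ or the corresponding operator norm, and $\hat\xi=\xi/|\xi|$.

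Let $p^w$ be the Weyl quantization of $p(x,\xi)$, whose values may be operators between Hilbert spaces. For a *scale* $r>0$ and a large absolute integer $n_0$, set
$$|p|_r:=\max_{|\gamma|+|\gamma'|\le n_0}r^{|\gamma'|-|\gamma|}\|\partial_x^\gamma\partial_\xi^{\gamma'}p\|_{L^\infty}.$$
The Calderón–Vaillancourt theorem and Taylor's formula for the Moyal product [Le, Chapter 2] give, after rescaling,
$$\|p^w\|\lesssim|p|_r,\qquad\|p^wq^w-(pq)^w\|\lesssim|\partial_\xi p|_r|\partial_xq|_r+|\partial_xp|_r|\partial_\xi q|_r .\tag{3.1}$$
For scalar $p$, with $\{p,q\}=\partial_\xi p\cdot\partial_xq-\partial_xp\cdot\partial_\xi q$, they also give
$$\|i[p^w,q^w]-\{p,q\}^w\|\lesssim\sum_{|\gamma|+|\gamma'|=2}|\partial_x^\gamma\partial_\xi^{\gamma'}p|_r\,|\partial_\xi^\gamma\partial_x^{\gamma'}q|_r .\tag{3.2}$$

Fix a radial cutoff $\psi\in C_c^\infty(\mathbb R^3\setminus0)$ equal to $1$ for $2^{-10}\le|\xi|\le2^{10}$. When the frequency $\nu$ is understood, we write
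$$a_J[\Phi]:=\big(a_J(\Phi(x),\xi)\,\psi(\xi/\nu)\big)^w ,$$
and similarly $\pi_J[\Phi]$ and $\mathcal A[\Phi]$. The operator $a_J[\Phi]$ is self-adjoint. Integration by parts in $\xi$ shows that the kernel of $a_J[\Phi]-a_J[\Phi']$ is
$$O\Big(\nu^4\langle\nu(x-y)\rangle^{-M}\,|\Phi-\Phi'|\big(\tfrac{x+y}2\big)\Big)\quad\text{for every }M.\tag{3.3}$$
In particular, this operator has norm $O(\nu\|\Phi-\Phi'\|_{L^\infty})$.

**Lemma 3.1.** *Uniformly for $\Psi$ in compact subsets of $\mathcal O$,*
$$|\hat\xi\times\hat\eta|\lesssim|V_J(\Psi,\xi)-V_K(\Psi,\eta)| .$$

*Proof.* By compactness, it suffices to work near unit vectors $\xi,\eta$ at which the right side vanishes. There $\eta=\pm\xi$ by (H3). The function $-a_K(\Psi,-\xi)$ is again an eigenvalue, and its ray velocity is $V_K(\Psi,-\xi)$. So we may assume $\eta=\xi$. Euler's identity $a_J=\xi\cdot V_J$ then forces $J=K$. By (H2), $V_J(\Psi,\cdot)$ is an immersion of $\mathbb S^2$, and the claim follows. ∎

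### 3.2. Choice of parameters

Let $\delta:=N_*-2$. Then $(\frac12+\delta)(3+\delta)=2$ and $\frac18<\delta<\frac16$. To a large frequency $\lambda$ we associate
$$\tau=\lambda^{-2\delta},\qquad\alpha=\lambda^{-\delta},\qquad\mu=\lambda^{1/2+\delta},\qquad\kappa=\lambda^{1-2\delta}.$$
These will be the size of a spacetime box, the size of an angular cap, and two frequency cutoffs. They satisfy
$$\alpha^2=\tau,\qquad\mu^2\tau=\lambda,\qquad\kappa=\lambda\tau,\qquad\lambda\mu^{-1-\delta}=\tau^{-1},\tag{3.4}$$
$$\tau^{-2}\ll\mu\ll\kappa\ll\mu/\alpha\ll\alpha\lambda,\qquad\lambda\tau^4\ll1\ll\lambda\tau^3 .\tag{3.5}$$
Every $\ll$ in (3.5) gains a power of $\lambda$.

### 3.3. The bootstrap assumption and notation for constants

In Sections 4–6, $\Psi$ is a smooth solution on $[0,T_*]$ with data as in Theorem 1.3, and $T_*\le1$ is small. We assume
$$\|\boldsymbol\partial\Psi\|_{L^2([0,T_*])L^\infty_x}\le1,\tag{3.6}$$
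and we put $\beta(t):=1+\|\boldsymbol\partial\Psi(t)\|_{L^\infty}$. Thus $\int\beta^2\,dt\le4$.

We have $|\Psi(t)-\Psi(0)|\le T_*^{1/2}$, and $\Psi(0)$ is bounded in $C^{1/2}$. Hence $\Psi$, and its mollifications at frequencies above some $\nu_0=\nu_0(D,\mathfrak K)$, take values in a fixed compact subset of $\mathcal O$.

Constants may depend on $N$, $D$, $\mathfrak K$ and the system, but not on $T_*$. We write $X\lessapprox Y$ if $X\le C_\epsilon\lambda^\epsilon Y$ for every $\epsilon>0$. A term is *negligible* if it is $O(\lambda^{-M})$ for every $M$.

## 4. Energy estimates and reduction to a frequency-localized Strichartz estimate

**Definition 4.1.** A *$(\nu,J)$-wave* is a vector-valued function $w$ on $[0,T_*]\times\mathbb R^3$, with Fourier support in $\nu/4\le|\xi|\le4\nu$, such that
$$\|w(t)\|\lesssim1,\qquad\|(D_t+a_J[\Psi])w(t)\|\lesssim\beta(t).$$

**Proposition 4.2** (Energy estimates and decomposition into waves). *For every $N'\ge2$ we have $\mathcal E_{N'}(t)\le C_{N'}\mathcal E_{N'}(0)$. For $\nu\geq\nu_0$ there are $(\nu,J)$-waves $w_{\nu,J}$ such that*
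$$\sum_Jw_{\nu,J}=\nu^{N-1}P_\nu\big(|D|\Psi,\partial_t\Psi\big).\tag{4.1}$$

*Proof.* Let $U_\nu=P_\nu(|D|\Psi,\partial_t\Psi)$, and apply $P_\nu$ to (1.1). We use the Moser estimates and the standard commutator estimate [BCD, Chapter 2]
$$\big\|\nu^{N-1}\|[P_\nu,G]\nabla h\|\big\|_{\ell^2_\nu}\lesssim\|\nabla G\|_{L^\infty}\|h\|_{H^{N-1}}+\|\nabla G\|_{H^{N-1}}\|h\|_{L^\infty}.$$
By the kernel bound behind (3.3), passing from the left to the Weyl quantization costs $O(\beta)$. We obtain $(D_t+\mathcal A[\Psi])U_\nu=F_\nu$, where
$$\big\|\nu^{N-1}\|F_\nu\|\big\|_{\ell^2_\nu}\lesssim\beta\min(\beta,1+\mathcal E_N)\,\mathcal E_N .\tag{4.2}$$
The two entries of the minimum come from estimating the coefficient of $\mathscr Q$ either by the tame product estimate or as a multiplier on $H^{N-1}$.

Let $\widetilde P_\nu$ be a smooth multiplier supported in $\nu/4\le|\xi|\le4\nu$ with $\widetilde P_\nu P_\nu=P_\nu$. Set
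$$w_{\nu,J}:=\nu^{N-1}\widetilde P_\nu\,\pi_J[\Psi_{\le\nu}]U_\nu .$$
Then (4.1) holds.

Evaluate all operators at $\Psi_{\le\nu}$, which costs $O(\beta)$ by (3.3). Since $a_J\pi_J=\pi_J\mathcal A$ as symbols, (3.1) at scale $\nu$ shows that the operators $a_J\pi_J-\pi_J\mathcal A$, $[a_J,\widetilde P_\nu]$ and $\partial_t\pi_J$ all have norm $O(\beta)$. Hence the functions $(D_t+a_J[\Psi])w_{\nu,J}$ also obey the bound (4.2).

The quantity $\sum_{\nu,J}\|w_{\nu,J}\|^2+\|P_{<\nu_0}(\Psi,\partial_t\Psi)\|^2$ is comparable to $\mathcal E_N^2$. By self-adjointness of $a_J[\Psi]$, and by (1.1) for the low frequencies, its time derivative is $O(\beta^2\mathcal E_N^2)$. Grönwall's inequality gives the energy estimate, and the same argument applies to every $N'\geq2$. Now $\mathcal E_N\lesssim1$, so (4.2) shows that $w_{\nu,J}$ is a $(\nu,J)$-wave. ∎

**Theorem 4.3** (Frequency-localized Strichartz estimate). *For $\lambda$ large, every $(\lambda,J)$-wave $v$ satisfies*
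$$\|v\|_{L^2([0,T_*])L^\infty_x}\lessapprox\lambda^{1+\delta}.$$

*Proof of Theorem 1.3, given Theorem 4.3.* By (4.1), $\|P_\lambda\boldsymbol\partial\Psi\|_{L^2L^\infty}\lessapprox\lambda^{N_*-N}$. We use Bernstein's inequality below a large frequency $\lambda_1$ and obtain
$$\|\boldsymbol\partial\Psi\|_{L^2([0,T_*])L^\infty}\lesssim(T_*\lambda_1)^{1/2}+\lambda_1^{-(N-N_*)/2}.$$
Choose first $\lambda_1$ and then $T$. For $T_*\le T$, this improves (3.6) by a factor of two.

By (H1), the system is symmetrizable. Thus smooth solutions exist locally, and they persist while their higher energies are bounded and $\Psi$ stays in a compact subset of $\mathcal O$ [Tay, Chapter 5]. Proposition 4.2 and a continuity argument finish the proof. ∎

## 5. Wave packets and the interaction estimate

Fix a large $\lambda$. All frequencies $\nu$ in Sections 5 and 6 lie in $[\tau^{-2},\lambda]$. The main result of this section is Proposition 5.3.

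### 5.1. Boxes and caps

Partition $[0,T_*]$ into $O(\tau^{-1})$ intervals $I=[t_I,t_I+|I|]$ with $\int_I\beta^2\le\tau$. Then $|I|\le\int_I\beta\le\tau$.

A *box* is a set $Q=I\times B(y_Q,\tau)$ with $y_Q\in\tau\mathbb Z^3$. Put $\Psi_Q=\Psi(t_I,y_Q)$ and $Q^*=I\times B(y_Q,C_*\tau)$, where $C_*$ is a constant much larger than all ray speeds. We write $Q'\sim Q$ if the two boxes have the same $I$ and $|y_Q-y_{Q'}|\le3C_*\tau$. Since $\Psi$ is bounded in $L^\infty C^{1/2}$,
$$|\Psi-\Psi_Q|\lesssim\alpha\quad\text{on }I\times B(y_Q,C\tau),\text{ for any fixed }C.\tag{5.1}$$

Let $\theta$ range over a maximal $\alpha/2$-separated subset of $\mathbb S^2$. A family $m_\theta(\xi)$ is *adapted* if $m_\theta$ is supported where $|\hat\xi-\theta|\le2\alpha$ and $\nu/16\le|\xi|\le16\nu$, and if $|\partial^\gamma m_\theta|\lesssim(\alpha\nu)^{-|\gamma|}$. Fix real adapted families $p_\theta,q_\theta$ such that $\sum_\theta p_\theta=1$ for $\nu/4\le|\xi|\le4\nu$, and $q_\theta=1$ on the support of $p_\theta$.

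**Lemma 5.1.** *For an adapted family, the map $z\mapsto([a_J[\Psi],m_\theta(D)]z)_\theta$ from $L^2$ to $\ell^2L^2$ has norm $O(\beta/\alpha)$. So does the map $(z_\theta)\mapsto\sum_\theta[a_J[\Psi],m_\theta(D)]z_\theta$ from $\ell^2L^2$ to $L^2$.*

*Proof.* Replacing $\Psi$ by $\Psi_{\le\alpha\nu}$ costs $O(\beta/\alpha)$ by (3.3). Then apply (3.1) at scale $\alpha\nu$ to the $\ell^2$-valued symbol $(m_\theta)_\theta$. The second claim follows by duality. ∎

### 5.2. Wave packets

Fix $\chi\in C_c^\infty(B(0,C_*/4))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,C_*/8)$. For a $(\nu,J)$-wave $w$ and $t\in I$, define
$$w_{Q,\theta}:=\chi_{Q,\theta}\,p_\theta(D)w,\qquad\chi_{Q,\theta}:=\chi\Big(\frac{x-y_Q-(t-t_I)V_J(\Psi_Q,\theta)}{\tau}\Big).$$
The cutoff equals $1$ on $I\times B(y_Q,2\tau)$, and $\alpha\nu\tau\ge\lambda^\delta$. Hence, for any adapted family,
$$m_\theta(D)p_\theta(D)w=m_\theta(D)w_{Q,\theta}+\text{negligible}\qquad\text{on }Q.\tag{5.2}$$
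The error is bounded by $\lambda^{-M}\|\langle(\cdot-y_Q)/\tau\rangle^{-2}p_\theta(D)w\|$, so it can be square-summed over $y_Q$. Put
$$f_{Q,\theta}=(D_t+a_J[\Psi])w_{Q,\theta},\qquad E_{Q,\theta}(w)=\sup_{t\in I}\|w_{Q,\theta}(t)\|^2,\qquad e_{Q,\theta}(w)=|I|\int_I\|f_{Q,\theta}\|^2dt .$$

**Lemma 5.2.** *For each $I$ and each $t\in I$,*
$$\sum_{y_Q,\theta}\|f_{Q,\theta}(t)\|^2\lesssim\frac{\beta(t)^2}{\alpha^2},\qquad\sum_{y_Q,\theta}e_{Q,\theta}\lesssim\tau,\qquad E_{Q,\theta}\lesssim\|w_{Q,\theta}(t)\|^2+e_{Q,\theta}.$$
*In particular, $\sum_{y_Q,\theta}E_{Q,\theta}\lesssim1$.*

*Proof.* Only the first bound needs an argument. The others follow from it and from self-adjointness.

By Lemma 5.1, it remains to estimate $[D_t+a_J[\Psi],\chi_{Q,\theta}]\,q_\theta(D)$ for fixed $\theta$, as a map from $L^2$ to $\ell^2_{y_Q}L^2$. Replace $\Psi$ by $\Psi_{\le\alpha\nu}$, at a cost of $O(\beta/\alpha)$, and work at scale $\alpha\nu$. By (3.2), $i$ times the commutator equals $k^w+O(\nu^{-1}\tau^{-2})$, where on the support of $q_\theta$
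$$k=\big(V_J(\Psi_{\le\alpha\nu}(x),\xi)-V_J(\Psi_Q,\theta)\big)\cdot\nabla\chi_{Q,\theta}.$$
By (3.1), $k^wq_\theta(D)=(kq_\theta)^w+O(\beta\tau^{-2}(\alpha\nu)^{-1})$. By (5.1), the difference of the velocities is $O(\alpha)$ on the support of $kq_\theta$. Thus
$$|kq_\theta|_{\alpha\nu}\lesssim\alpha\tau^{-1}+\beta(\tau\alpha\nu)^{-1}.$$
Since $\nu\ge\tau^{-2}$ and $\alpha^2=\tau$, all these errors are $O(\beta/\alpha)$. ∎

### 5.3. The interaction estimate

**Proposition 5.3.** *If $v$ is a $(\lambda,J)$-wave and $w$ is a $(\nu,K)$-wave, then*
$$\sum_Q\sum_{Q'\sim Q}\sum_{\theta,\theta'}\frac{|I|}{\tau}\,|\theta\times\theta'|^2\,E_{Q,\theta}(v)\,E_{Q',\theta'}(w)\lesssim1 .$$

Without the angular factor, the left side could be as large as $\tau^{-1}$.

*Proof.* **Step 1: A positive phase space density.** Fix a real even $\varphi\in C_c^\infty$ with $\|\varphi\|=1$. Put $\varphi_x=\tau^{-3/2}\varphi((\cdot-x)/\tau)$ and
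$$H_w(t,x,\xi):=(2\pi)^{-3}\big|\widehat{\varphi_xw}(t,\xi)\big|^2 .$$
Then $H_w\geq0$ and $\int H_w=\|w\|^2$. Also $\int mH_w=\langle(m*\mathcal G)^ww,w\rangle$, where $\mathcal G(x,\xi)=\mathcal G_0(x/\tau,\tau\xi)$ and $\mathcal G_0$, the Wigner function of $\varphi$, is Schwartz with integral one.

Define
$$\mathcal V_K(t,x,\xi):=\nabla_\xi\big(a_K(\Psi_{\le1/\tau}(t,x),\xi)\psi(\xi/\nu)\big).$$
We claim that if $|\partial_x^\gamma\partial_\xi^{\gamma'}m|\lesssim\tau^{-|\gamma|}\nu^{-|\gamma'|}$, then
$$\frac d{dt}\int mH_w=\int(\mathcal V_K\cdot\nabla_xm)H_w+O(\beta).\tag{5.3}$$

To see this, let $\widetilde m=m*\mathcal G$. Up to $O(\beta)$, the left side equals $\langle i[a_K[\Psi_{\le\nu}],\widetilde m^w]w,w\rangle$. We apply (3.2) at scale $\nu$. The remainder is $O(\beta+\nu^{-1}\tau^{-2})=O(\beta)$, and the term $\partial_xa_K\cdot\partial_\xi\widetilde m$ of the Poisson bracket is $O(\beta)$. In the other term we may replace $\partial_\xi a_K$ by $\mathcal V_K$, because $|\Psi_{\le\nu}-\Psi_{\le1/\tau}|\lesssim\tau\beta$. Finally, with $z=(x,\xi)$,
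$$\mathcal V_K\cdot\nabla_x\widetilde m-(\mathcal V_K\cdot\nabla_xm)*\mathcal G=\int\big(\mathcal V_K(z)-\mathcal V_K(z-z')\big)\cdot\nabla_xm(z-z')\,\mathcal G(z')\,dz' .$$
The $|\cdot|_\nu$ norm of this symbol is $O\big(\tau^{-1}(\beta\tau+(\tau\nu)^{-1})\big)=O(\beta)$. This proves (5.3).

**Step 2: The interaction functional.** Define $\mathcal V_J$ in the same way at frequency $\lambda$. Let
$$\mathbf n(x)=\frac{x}{(\tau^2+|x|^2)^{1/2}},\qquad\Delta\mathcal V=\mathcal V_J(t,x,\xi)-\mathcal V_K(t,x',\eta),$$
$$\mathcal M(t):=\iint\mathbf n(x-x')\cdot\Delta\mathcal V\;H_v(t,x,\xi)H_w(t,x',\eta).$$
Then $|\mathcal M|\lesssim1$, and the space and time derivatives of $\mathcal V_J,\mathcal V_K$ are $O(\beta)$. Apply (5.3) in each pair of variables with the other pair frozen. This gives
$$\mathcal M'(t)=\iint\nabla\mathbf n(x-x')[\Delta\mathcal V,\Delta\mathcal V]\,H_vH_w+O(\beta).$$
The matrix $\nabla\mathbf n(x)$ is at least $\tau^2(\tau^2+|x|^2)^{-3/2}$ times the identity. Therefore
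$$\frac1\tau\int_0^{T_*}\iint_{|x-x'|\le C\tau}|\Delta\mathcal V|^2H_vH_w\,dt\lesssim1 .\tag{5.4}$$

**Step 3: Comparison with the packets.** We have
$$\|w_{Q,\theta}\|^2\le\int_{|x-y_Q|\le C\tau}\|\varphi_xp_\theta(D)w\|^2dx .$$
By (3.1) at scale $\alpha\nu$,
$$\sum_\theta\int\|[\varphi_x,p_\theta(D)]w\|^2dx\lesssim(\tau\alpha\nu)^{-2}\le\tau .$$
Together with Lemma 5.2, this shows that for each $t\in I$,
$$E_{Q,\theta}(w)\lesssim\int_{|x-y_Q|\le C\tau}\int_{\operatorname{supp}p_\theta}H_w(t,x,\xi)\,d\xi\,dx+e'_{Q,\theta}(t),\qquad\sum_{y_Q,\theta}e'_{Q,\theta}(t)\lesssim\tau .$$
The same holds for $v$.

Insert these bounds into the sum to be estimated, and average over $t\in I$. The terms containing $e'$ contribute $O(1)$. In the remaining term, Lemma 3.1 and (5.1) give $|\theta\times\theta'|^2\lesssim|\Delta\mathcal V|^2+\alpha^2$. The part with $\alpha^2=\tau$ contributes $O(1)$, and (5.4) bounds the other part. ∎

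## 6. Dispersive estimates and the proof of Theorem 4.3

### 6.1. A dispersive estimate

Given a direction $\theta$, we use coordinates $x=(x',x_3)$ with $e_3=\theta$, and we write $\nabla'$ for the gradient in $x'$. Let $c_0>0$ be a small constant.

**Lemma 6.1.** *Let $Q$ be a box, let $[t',t]\subset I$, and put $\ell=t-t'$. Let $\alpha\le\sigma\le c_0$ and $\epsilon>0$. Suppose that*
$$r_\perp:=(\nu/\ell)^{1/2}\le r_\parallel\le\min\big(r_\perp/\sigma,\ \sigma\nu^{1-\epsilon}\big).$$
*Write $\tilde\partial=(r_\perp^{-1}\nabla',r_\parallel^{-1}\partial_3)$, and let $\Phi(t,x)$ satisfy:*

- *(a) $|\tilde\partial^\gamma\Phi|\lesssim1$ for all $\gamma$, and $|\nabla\Phi|\lesssim\beta$;*
- *(b) $|\Phi-\Psi_Q|\lesssim\alpha$ on $Q^*$;*
- *(c) $\nu\int_{t'}^t\sup_{B(y_Q,C_*\tau)}|\tilde\partial^\gamma\Phi|\,dt$ is at most $c_0$ for $|\gamma|=2$, and is $O(1)$ for each $|\gamma|>2$.*

*Let $S$ be the propagator of $D_t+a_J[\Phi]$ from $t'$ to $t$. Let $q$ be real and supported where $|\hat\xi-\theta|\le2\sigma$ and $\nu/16\le|\xi|\le16\nu$, with $|\partial^\gamma q|\lesssim(\sigma\nu)^{-|\gamma|}$. Then, for $|y-y_Q|\le\tau$, the kernel $\mathcal K(x,y)$ of $q(D)Sq(D)$ satisfies*
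$$|\mathcal K(x,y)|\lesssim\nu^{2+3\epsilon}\ell^{-1}.$$
*It is negligible unless $|x-y-\ell V_J(\Psi_Q,\theta)|\lesssim\sigma\ell$.*

*Proof.* **Step 1: The rescaled symbol.** Rescale $[t',t]$ to $s\in[0,1]$. Put $X=(r_\perp x',r_\parallel x_3)$, with dual variable $\Xi$, and let $Y$ correspond to $y$. Let $b(s,z)$, where $z=(X,\Xi)$, be $\ell$ times the symbol of $a_J[\Phi]$. By (a), all $z$-derivatives of $b$ are $O(\nu)$.

Put $R=\nu^{\epsilon/2}$. Call a bicharacteristic $z(s)$ *relevant* if it starts within distance $R$ of $Y$, with frequency in
$$\{|\xi'|\le4\sigma\xi_3,\ \nu/32\le\xi_3\le32\nu\}.$$
This set contains the $R$-neighborhood, in the variable $\Xi$, of the support of $q$.

Along a relevant bicharacteristic, $\xi$ changes by $O(\nu\tau)$. Hence its $R$-neighborhood lies over $Q^*$ and in the region where $|\xi'|\lesssim\sigma\nu$ and $\psi(\xi/\nu)=1$. There, homogeneity gives
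$$|\partial_{\xi'}^j\partial_{\xi_3}^ka_J|\lesssim\nu^{1-j-k}\sigma^{\max(2-j,0)},\qquad j+k\ge2 .$$
Since $\ell r_\perp^2=\nu$ and $\sigma r_\parallel\le r_\perp$, all $\Xi$-derivatives of $b$ of order at least two are bounded.

A derivative involving exactly one $X$ and at least one $\Xi$ has time integral $O(\sigma^{-1}\int_I\beta)=O(\alpha)$. A derivative involving at least two $X$'s is controlled by (c) and by $\nu r_\perp^{-2}\int_I\beta^2\le\ell\tau$. Consequently,
$$\int_0^1\sup_{|z-z(s)|\le R}|\partial_z^\gamma b|\,ds\lesssim1\quad(|\gamma|\ge2),\qquad\int_0^1\big(|b_{XX}|+|b_{X\Xi}|\big)(s,z(s))\,ds\lesssim c_0 .\tag{6.1}$$

**Step 2: Coherent states.** Let $g_z$ be the unit Gaussian coherent state at $z$. Conjugate the equation by the phase space translation along a relevant $z(s)$, and remove a phase factor. The symbol becomes the Taylor remainder
$$\mathfrak r(s,z)=b(s,z(s)+z)-b(s,z(s))-z\cdot\partial_zb(s,z(s)).$$
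Let $\mathfrak r_R$ be $\mathfrak r$ smoothly truncated to $|z|\le R$. By (6.1),
$$|\partial_z^\gamma\mathfrak r_R|\le k_\gamma(s)\langle z\rangle^{\max(2-|\gamma|,0)},\qquad\|k_\gamma\|_{L^1}\lesssim1 .$$
The commutator of $\mathfrak r_R^w$ with a monomial of degree $k$ in $(X,D)$ is therefore controlled by the monomials of degree at most $k$. By Grönwall's inequality, the solution of $(D_s+\mathfrak r_R^w)g=0$ with data $g_0$ stays bounded in the Schwartz space.

The symbol $\mathfrak r-\mathfrak r_R$ is polynomially bounded and vanishes for $|z|\le R/2$, so $(\mathfrak r-\mathfrak r_R)^wg$ is negligible in $L^1L^2$. Since $S$ is unitary, it follows that
$$|q(D)Sg_{z(0)}(X)|\lesssim\langle X-X(1)\rangle^{-M}+\lambda^{-M}.$$

**Step 3: Counting.** In the rescaled variables, the kernel is
$$(2\pi)^{-3}\int\overline{q(D)g_z(Y)}\;q(D)Sg_z(X)\,dz .$$
The first factor is bounded, and it decays rapidly in the distance from $z$ to $\{Y\}\times\operatorname{supp}q$. Up to negligible terms, the kernel is thus bounded by the measure of the relevant initial points for which $|X(1)-X|\le R$.

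Fix $X(0)$ and $\Xi_3(0)$. By (6.1) and the linearized Hamilton equations,
$$\frac{\partial X'(1)}{\partial\Xi'(0)}=\int_0^1b_{\Xi'\Xi'}\,ds+O(c_0)=\frac{\nu}{\xi_3(0)}\,\partial_{\xi'}^2a_J(\Psi_Q,\theta)+O(c_0).$$
The last matrix is invertible by (H2), and $\Xi'(0)$ ranges over a disc. For small $c_0$, the map $\Xi'(0)\mapsto X'(1)$ is therefore bi-Lipschitz. The measure in question is $O(R^3\cdot R^2\cdot\nu/r_\parallel)$. Multiplying by the Jacobian $r_\perp^2r_\parallel$ gives the first claim.

By (b), relevant rays have velocity $V_J(\Psi_Q,\theta)+O(\sigma)$. Also $R/r_\perp=R\ell r_\perp/\nu\le\sigma\ell$. This gives the second claim. ∎

The first consequence is Tataru's short-time estimate [Ta], in the form we need.

**Lemma 6.2.** *Let $I'\subset I$ with $|I'|\le\ell_\nu:=(\nu\tau)^{-1/2}$. If $z$ has Fourier support in $\nu/16\le|\xi|\le16\nu$, then*
$$\|z\|_{L^2(I')L^\infty}\lessapprox\nu\big(\|z\|_{L^\infty(I')L^2}+\|(D_t+a_J[\Psi])z\|_{L^1(I')L^2}\big).$$

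*Proof.* After subdividing, we may assume that $|I'|$ is at most a small multiple of $\ell_\nu$. Take $\Phi=\Psi_{\le r}$ with $r=(\nu/\ell_\nu)^{1/2}$. By (3.3), replacing $\Psi$ with $\Phi$ changes the source by at most
$$\nu r^{-1}\int_{I'}\beta\le\nu r^{-1}(\ell_\nu\tau)^{1/2}=1$$
times a constant multiple of $\|z\|_{L^\infty L^2}$.

Split frequency space into $O(1)$ sectors, and use Lemma 6.1 with $\sigma=c_0$ and $r_\parallel=r_\perp$. (A slightly larger annulus does not affect its proof.) Condition (c) holds because
$$\ell r\int_{t'}^t\beta\le\ell r(\ell\tau)^{1/2}=(\ell/\ell_\nu)^{3/2}.$$
For $\ell\lesssim\nu^{-1+2\epsilon}$, use the trivial kernel bound $\nu^3$ instead. The kernel is thus $\lessapprox\min(\nu^3,\nu^2/\ell)$. The $TT^*$ argument, Schur's test and Duhamel's formula finish the proof. ∎

### 6.2. Transverse derivatives of the coefficients

For a box $Q$ and a direction $\theta$, define
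$$G_{Q,\theta}(t):=\sum_{\tau^{-2}<\nu\le\kappa}\nu^\delta\|\nabla'P_\nu\Psi(t)\|_{L^\infty(B(y_Q,2C_*\tau))},\qquad\Gamma_{Q,\theta}:=1+\frac1\tau\Big(|I|\int_IG_{Q,\theta}^2\,dt\Big)^{1/2}.$$
The next proposition says that $\Gamma_{Q,\theta}$ is essentially bounded on average, when the average is weighted by the energy of a given wave.

**Proposition 6.3.** *We have $\Gamma_{Q,\theta}\lessapprox\tau^{-1/2}$. For every $(\lambda,J)$-wave $v$,*
$$\sum_{Q,\theta}\Gamma_{Q,\theta}^2\,E_{Q,\theta}(v)\lessapprox\tau^{-1}.$$

*Proof.* By (4.1) and $N>2+\delta$, the function $\nu^\delta\nabla'P_\nu\Psi$ is dominated by $\nu^{-1}\sum_K|\nabla'|D|^{-1}w_{\nu,K}|$. Fix $w=w_{\nu,K}$ and $Q'\sim Q$. By (5.2), $\nabla'|D|^{-1}w$ agrees on $Q'$, up to a negligible error, with
$$z=\sum_{\theta'}m_{\theta'}(D)w_{Q',\theta'},\qquad m_{\theta'}=iq_{\theta'}(\xi)\,\xi'/|\xi| .$$
This family is adapted, and $|m_{\theta'}|\lesssim|\theta\times\theta'|+\alpha$. By almost orthogonality and Lemmas 5.1 and 5.2,
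$$\|z\|^2_{L^\infty(I)L^2}\lesssim\tau+\sum_{\theta'}|\theta\times\theta'|^2E_{Q',\theta'}(w),\qquad\|(D_t+a_K[\Psi])z\|_{L^1(I)L^2}\lesssim\alpha^{-1}\int_I\beta\le\tau^{1/2}.$$
Since $\nu\le\kappa$ and $\lambda\tau^4\le1$, we have $|I|\le\ell_\nu$. So Lemma 6.2 applies on all of $I$. Summing over $\nu$, $K$ and $Q'$ gives
$$\int_IG_{Q,\theta}^2\,dt\lessapprox\tau+\sum_{\nu,K}\sum_{Q'\sim Q}\sum_{\theta'}|\theta\times\theta'|^2E_{Q',\theta'}(w_{\nu,K}).$$
The right side is $\lessapprox1$, which proves the first claim. For the second, multiply by $\tau^{-2}|I|E_{Q,\theta}(v)$ and sum. Then use Proposition 5.3 and the bound $\sum_{Q,\theta}E_{Q,\theta}(v)\lesssim\tau^{-1}$. ∎

### 6.3. Direction-dependent regularization

Fix $\zeta\in C_c^\infty(\mathbb R^2)$ equal to $1$ on the unit disc, and set
$$\Phi_\theta:=\zeta(D'/\mu)\,\Psi_{\le\kappa}.$$
Globally, $|\nabla\Phi_\theta|\lesssim\beta$ and $|\Psi-\Phi_\theta|\lesssim\min(\beta/\mu,\mu^{-1/2})$.

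**Lemma 6.4.** *With suprema taken over $B(y_Q,C_*\tau)$,*
$$|I|\int_I\lambda^2\sup|\Psi-\Phi_\theta|^2\,dt\lesssim\Gamma_{Q,\theta}^2,\qquad\int_I\sup|(\nabla')^j\Phi_\theta|\,dt\lesssim\mu^{j-2}\,\frac{\Gamma_{Q,\theta}}{\tau}\quad(j\ge2).$$

*Proof.* The operator $1-\zeta(D'/\mu)$ is $\mu^{-1}\nabla'$ followed by convolution in $x'$ with a kernel of bounded mass, concentrated at scale $\mu^{-1}$. It annihilates $P_\nu\Psi$ for $\nu<\mu/2$. Hence
$$\sup|\Psi-\Phi_\theta|\lesssim\kappa^{-1}\beta+\mu^{-1-\delta}G_{Q,\theta}.$$

Next, $(\nabla')^j\zeta(D'/\mu)P_\nu\Psi$ is obtained from $\nabla'P_\nu\Psi$ by convolution with a kernel of mass $O(\min(\nu,\mu)^{j-1})$, concentrated at a scale at most $\tau^2$. Treating $\Psi_{\le\tau^{-2}}$ by Bernstein's inequality, we find
$$\sup|(\nabla')^j\Phi_\theta|\lesssim\mu^{j-2}\big(\tau^{-2}\beta+\mu^{1-\delta}G_{Q,\theta}\big).$$
In both estimates the tails of the kernels are negligible. Now integrate, and use $\lambda/\kappa=\lambda\mu^{-1-\delta}=\tau\mu^{1-\delta}=\tau^{-1}$. ∎

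**Proposition 6.5.** *Fix $Q$ and $\Gamma\ge1$. Let $\mathscr C$ be a set of caps with $\Gamma_{Q,\theta}\le\Gamma$. Let $I'\subset I$ with $|I'|\le c_1\tau/\Gamma$, where $c_1$ is a small constant. If $(D_t+a_J[\Phi_\theta])v_\theta=F_\theta$ at frequency $\lambda$, then*
$$\Big\|\sum_{\theta\in\mathscr C}q_\theta(D)v_\theta\Big\|_{L^2(I')L^\infty(B(y_Q,\tau))}\lessapprox\lambda\big(\|v_\theta\|_{L^\infty(I')\ell^2_\theta L^2}+\|F_\theta\|_{L^1(I')\ell^2_\theta L^2}\big).$$

*Proof.* Let $S_\theta$ be the propagators. By Duhamel's formula, it suffices to bound the operator
$$\mathcal T(h_\theta):=\sum_\theta q_\theta(D)S_\theta(t,t_0)h_\theta$$
on $\ell^2L^2$, uniformly in $t_0\in I'$. Put $\ell_1=(\lambda\tau^2)^{-1}$. By (3.5), $\ell_1\le\ell_\lambda$.

*Short times.* Let $z=\mathcal T(h_\theta)$. By Lemma 5.1, (3.3) and almost orthogonality,
$$\|(D_t+a_J[\Psi])z\|\lesssim(\alpha^{-1}+\lambda/\mu)\,\beta\,\|h_\theta\|_{\ell^2L^2}.$$
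On an interval of length $\ell_1$ we have $\int\beta\le(\ell_1\tau)^{1/2}=\mu/\lambda$. So Lemma 6.2 gives the desired bound on any such interval.

*Separated times.* Let $t,t'\in I'$ with $\ell=t-t'\ge\ell_1$. We apply Lemma 6.1 to $\Phi_\theta$, with $\sigma=\alpha$ and $r_\parallel=\mu/\alpha$. Here $\mu\le r_\perp\le\kappa$, so the conditions on the scales follow from (3.5). Conditions (a) and (b) follow from the frequency support of $\Phi_\theta$ and from (5.1).

For (c), a derivative containing $\partial_3$ contributes
$$O\Big(\lambda r_\parallel^{-1}\int_I\beta\Big)=O(\kappa/r_\parallel)=o(1).$$
A purely transverse derivative contributes $O(\ell\Gamma/\tau)=O(c_1)$, by Lemma 6.4.

Hence the kernel of $q_\theta(D)S_\theta(t,t')q_\theta(D)$ is $\lessapprox\lambda^2/\ell$. It is negligible unless $V_J(\Psi_Q,\theta)=(x-y)/\ell+O(\alpha)$. By Lemma 3.1, only $O(1)$ caps satisfy this condition for given $x$ and $y$. So the kernel of $\mathcal T\mathcal T^*$, which is the sum over $\theta$, is also $\lessapprox\lambda^2/\ell$.

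Now cut $I'$ into intervals of length $\ell_1$. In $\mathcal T\mathcal T^*$, bound the diagonal and adjacent blocks by the short-time estimate. Bound the remaining blocks by Schur's test. ∎

### 6.4. Proof of Theorem 4.3

Fix $Q$. By (5.2), $v=\sum_\theta q_\theta(D)v_{Q,\theta}$ on $Q$, up to negligible errors. Put
$$F_\theta:=(D_t+a_J[\Phi_\theta])v_{Q,\theta}.$$
The packets are supported in $B(y_Q,C_*\tau/2)$. Thus (3.3) and Lemma 6.4 give
$$|I|\int_I\|F_\theta\|^2dt\lesssim e_{Q,\theta}(v)+\Gamma_{Q,\theta}^2E_{Q,\theta}(v).$$

Sort the caps into $O(\log\lambda)$ classes on which $\Gamma/2<\Gamma_{Q,\theta}\le\Gamma$. For each class, cut $I$ into $O(\Gamma)$ intervals and apply Proposition 6.5 on each of them. This yields
$$\|v\|^2_{L^2L^\infty(Q)}\lessapprox\lambda^2\sum_\theta\big(\Gamma_{Q,\theta}^2E_{Q,\theta}(v)+e_{Q,\theta}(v)\big),$$
up to negligible errors that are summable in $Q$. The boxes cover $[0,T_*]\times\mathbb R^3$. Summing over them and using Proposition 6.3 and Lemma 5.2, we obtain
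$$\|v\|^2_{L^2L^\infty}\lessapprox\lambda^2\tau^{-1}=\lambda^{2+2\delta}.$$
This proves Theorem 4.3, and with it Theorem 1.3. ∎

## 7. The waveguide and the proof of Theorem 1.4

Write (1.2) as $\mathcal N(u)=0$, and let $C'(\nabla u)$ be the part of $C(\nabla u)$ that is linear in $\nabla u$. From now on $x'=(x_1,x_2)$.

Suppose that $u$ is equivariant under rotations about the $x_3$-axis and that $\nabla u$ is small. The largest eigenvalue $a^2(t,x,\xi)$ of $C_{ij,kl}(\nabla u)\xi_j\xi_l$ is simple. By symmetry, the Hamiltonian flow of $a$ preserves the set $\{x'=\xi'=0,\ \xi_3>0\}$. On this set $a=\mathfrak c\,\xi_3$, where $\mathfrak c=C_{33,33}(\nabla u)^{1/2}$. These *axial rays* solve
$$\dot x_3=\mathfrak c,\qquad\dot\xi_3=-\xi_3\,\partial_3\mathfrak c .\tag{7.1}$$

The main step is the following proposition.

**Proposition 7.1** (Compression of a ray). *Let $2<N<N_*$, $\eta,T\in(0,1)$ and $\mathsf M>1$. There is a smooth equivariant solution $u^0$ on $[0,T]$ such that*
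$$\|u^0(0)\|_{H^{N+1}}+\|\partial_tu^0(0)\|_{H^N}+\|\nabla u^0\|_{L^\infty_{t,x}}\le\eta ,$$
*and such that the axial ray starting from $x_3=0$ satisfies $\xi_3(T)>\mathsf M\,\xi_3(0)$.*

### 7.1. A stability lemma

Let $\eta_0>0$ be a small constant depending on $W$.

**Lemma 7.2.** *Let $u^a$ be a family of smooth functions on $[0,T]\times\mathbb R^3$, indexed by $\Lambda\to\infty$. Assume that $\|\nabla u^a\|_{L^\infty_{t,x}}\le\eta_0$ and*
$$\|\nabla\boldsymbol\partial u^a\|_{L^1L^\infty}\lesssim1,\qquad\|\nabla u^a\|_{L^1L^\infty}\lesssim\Omega/\Lambda,\qquad\|\boldsymbol\partial u^a\|_{L^\infty H^k}\lesssim_k\Lambda^k,\qquad\|\mathcal N(u^a)\|_{L^1L^2}\le\rho .$$
*Assume also that $1\le\Omega\le\Lambda$, that $\rho\ge\Lambda^{-10}$, and that $\Lambda^2\Omega^{1/2}\rho\le\Lambda^{-\epsilon_1}$ for some $\epsilon_1>0$.*

*Then, for large $\Lambda$, the solution $u$ with the data of $u^a$ is smooth on $[0,T]$, and $\|\boldsymbol\partial u\|_{L^\infty H^k}\lesssim_k\Lambda^k$. For every $\epsilon_2>0$, the difference $h=u-u^a$ satisfies*
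$$\|\boldsymbol\partial h\|_{L^\infty L^2}\lesssim\rho,\qquad\Lambda\|\boldsymbol\partial h\|_{L^2L^\infty}+\|\nabla\boldsymbol\partial h\|_{L^2L^\infty}\lesssim\Lambda^{2+\epsilon_2}\Omega^{1/2}\rho .$$

*Proof.* Make the bootstrap assumption
$$\Lambda\|\nabla h\|_{L^1L^\infty}+\|\nabla\boldsymbol\partial h\|_{L^1L^\infty}\le\eta_0 .$$
Then $|\nabla u|\le2\eta_0$, and the usual tame energy estimates give the $H^k$ bounds.

With $\overline C=\int_0^1C(\nabla u^a+s\nabla h)\,ds$, we have
$$\partial_t^2h-\operatorname{div}(\overline C\nabla h)=-\mathcal N(u^a).$$
The tensor $\overline C$ is symmetric and close to $C(0)$, and $\|\partial_t\overline C\|_{L^1L^\infty}\lesssim1$. The basic energy estimate therefore gives $\|\boldsymbol\partial h\|_{L^\infty L^2}\lesssim\rho$.

Let $\nu=\Lambda^{1+\epsilon'}$ with $\epsilon'$ small. Frequencies above $\nu$ contribute $O(\Lambda^{-M})$ for every $M$, by the $H^k$ bounds. For the remaining frequencies, cut $[0,T]$ into $O(\Omega)$ intervals on which $\|\overline C-C(0)\|_{L^1L^\infty}\lesssim\Lambda^{-1}$. On each interval,
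$$\|P_{\le2\nu}\mathcal L_0h\|_{L^1L^2}\lesssim\Lambda^{\epsilon'}\rho .$$
The Helmholtz decomposition splits $\mathcal L_0$ into two constant-coefficient wave operators. Their Strichartz estimates give $\|P_{\le\nu}\boldsymbol\partial h\|_{L^2L^\infty}\lesssim\nu^{1+\epsilon'}\Lambda^{\epsilon'}\rho$ on each interval. Summing the squares proves the stated bound, which improves the bootstrap assumption. ∎

### 7.2. The shear waveguide

Let $\lambda\to\infty$, and keep $\mu=\lambda^{1/2+\delta}$. Fix $\epsilon>0$ small in terms of $N_*-N$, and put
$$\omega=\frac{\mu^2}{\lambda},\qquad\varsigma=\frac{\mu^3}{\lambda^2}=\lambda^{3\delta-1/2},\qquad n=\lambda^\epsilon,\qquad L=\lambda^{\epsilon^2},\qquad Y=\mu x',\qquad Z=\lambda(x_3-t).$$
Note that $\varsigma$ is a negative power of $\lambda$. The exponent in each factor $L^C$ below is absolute.

Define functions $\phi$, $b$ and $\mathfrak q$ of the variable $s=\omega t$ by
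$$b=1+\tfrac12\cos3\phi,\qquad\phi'=b^{-2},\qquad\phi(0)=0,\qquad\mathfrak q=b^{-4}-b''/b .$$
Both $b$ and $\mathfrak q$ are smooth and periodic.

Since $c<1$, the hyperplane $\{x_3=t\}$ is spacelike for $\partial_t^2-c^2\Delta$. Let $\Theta$ solve $(\partial_t^2-c^2\Delta)\Theta=0$ with the following data on this hyperplane:
$$\Theta=0,\qquad\partial_3\Theta=-\frac{\omega}{16(\mathsf g-\mathsf g')\lambda\mu^2}\,\mathfrak q(\omega t)\,|Y|^4\,\zeta(Y/L)\,\zeta_0(t).$$
Here $\zeta$ is a radial cutoff equal to $1$ on the unit disc, and $\zeta_0\in C_c^\infty$ equals $1$ on $[0,1]$. Set
$$w:=\nabla\partial_3\Theta-e_3\Delta\Theta .$$
Then $w$ is equivariant, $\operatorname{div}w=0$ and $\mathcal L_0w=0$. Moreover $\partial_3w_3=-(\partial_1^2+\partial_2^2)\partial_3\Theta$. By (1.4),
$$C'_{33,33}(\nabla w)=\frac\omega\lambda\,\mathfrak q(\omega t)|Y|^2\qquad\text{for }x_3=t\in[0,1],\ |Y|\le L .\tag{7.2}$$

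We claim that for $j\ge0$,
$$|\boldsymbol\partial^jw|\lesssim L^C\frac\omega\lambda\,\mu^{j-1}\langle\mu(x_3-t)\rangle^{-1/2},\qquad\|\boldsymbol\partial^jw\|_{L^2(\Sigma)}\lesssim L^C\frac\omega\lambda\,\mu^{j-2},\tag{7.3}$$
where $\Sigma$ is any level set of $t$ or of $x_3-t$.

The second bound is the energy identity. For the first, make the Lorentz transformation for the speed $c$ that turns a multiple of $x_3-t$ into the time variable. The data are then supported in a straight tube of radius $r_0\lesssim L/\mu$. Such a tube contains a fraction $O(\min(1,(r_0/r)^{3/2}))$ of any sphere of radius $r$. Kirchhoff's formula gives the claim.

We have $\mathcal N(w)=O(|\nabla w||\nabla^2w|)$. Integrating over the level sets of $x_3-t$ and using (7.3), we find
$$\|\mathcal N(w)\|_{L^2L^2}\lesssim L^C(\omega/\lambda)^2\mu^{-1/2}=L^C\varsigma^{3/2}(\lambda\mu)^{-1}.$$
Also $|\nabla w|\lesssim L^C\varsigma/\mu$ and $|\nabla\boldsymbol\partial w|\lesssim L^C\varsigma$. So Lemma 7.2 applies with $\Lambda=\mu$ and $\Omega=1$. It gives an exact solution $\bar u$ with the data of $w$, and
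$$\lambda\|\nabla(\bar u-w)\|_{L^2L^\infty}+\|\nabla\boldsymbol\partial(\bar u-w)\|_{L^2L^\infty}\lesssim\varsigma .\tag{7.4}$$

### 7.3. The profile of the guided pulse

We write $O_*(K)$ for a function of $(t,Y,Z)$ that is bounded by $C_MK\langle Y\rangle^{-M}\langle Z/n\rangle^{-M}$ for every $M$. Such a function has norm $O(K\mu^{-1}(n/\lambda)^{1/2})$ in $L^2_x$.

**Lemma 7.3.** *For each real constant $\mathsf A$ there is a real function $\mathcal U(t,Y,Z)$ with the following properties. It is radial in $Y$, its $Z$-frequencies lie in $\frac12\le|k|\le3$, and $\partial_t^j\partial_{Y,Z}^\gamma\mathcal U=O_*(\omega^j)$. Moreover,*
$$2\mathcal U_{tZ}+\omega\big(\Delta_Y\mathcal U+\mathfrak q(\omega t)|Y|^2\mathcal U_{ZZ}\big)+\mathsf g\,\mathcal U_Z\mathcal U_{ZZ}=O_*(1/n),\tag{7.5}$$
$$\mathcal U(t,0,Z)=\mathsf A\,b^{-1}\operatorname{Re}\big(e^{-3i\phi}e^{iZ}\big)+O(1/n)\quad\text{in }C^2(|Z|\le1).\tag{7.6}$$

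*Proof.* Use the lens transformation
$$\mathcal U=b^{-1}\widetilde{\mathcal U}(\phi,X,z),\qquad X=Y/b,\qquad z=Z+\frac{b'}{2b}|Y|^2 .$$
Since $b''/b+\mathfrak q=b^{-4}$, the chain rule turns the left side of (7.5) into
$$b^{-3}\big(\omega\,\mathcal H\widetilde{\mathcal U}+\mathsf g\,b\,\widetilde{\mathcal U}_z\widetilde{\mathcal U}_{zz}\big),\qquad\mathcal H:=2\partial_\phi\partial_z+\Delta_X+|X|^2\partial_z^2 .$$
Let $\mathsf L_j$ be the Laguerre polynomials. For $k>0$, the operator $\mathcal H$ annihilates the harmonic oscillator modes
$$e_{j,k}:=e^{-i(2j+1)\phi}\,\mathsf L_j(k|X|^2)\,e^{-k|X|^2/2}\,e^{ikz}.$$

Fix a real Schwartz function $\chi$ with $\chi(0)=1$ and compactly supported Fourier transform. Write $\chi(z)^p=\int\vartheta_p(k)e^{ikz}dk$ for $p=1,2$, and set
$$\mathcal P_{j,p}:=\int\vartheta_p(k)\,e_{j,\,p+k/n}\,dk .$$
Then $\mathcal H\mathcal P_{j,p}=0$. Taylor expansion in $k/n$ gives $\mathcal P_{j,p}=\chi(z/n)^pe_{j,p}+O_*(1/n)$, and the same holds for its derivatives.

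We take $\widetilde{\mathcal U}^{(1)}=\mathsf A\operatorname{Re}\mathcal P_{1,1}$. This mode is chosen because of the identity
$$\mathsf L_1(r)^2=(1-r)^2=\tfrac12\big(\mathsf L_0(2r)+\mathsf L_2(2r)\big),$$
in which $\mathsf L_1(2r)$ does not appear. Since $\partial_z|\partial_z\mathcal P_{1,1}|^2=O_*(1/n)$, we obtain
$$\widetilde{\mathcal U}^{(1)}_z\widetilde{\mathcal U}^{(1)}_{zz}=-\frac{\mathsf A^2}8\,\partial_z\operatorname{Re}\big(e^{-5i\phi}\mathcal P_{0,2}+e^{-i\phi}\mathcal P_{2,2}\big)+O_*(1/n).$$

As a function of $\phi$, $b$ has only the Fourier modes $0$ and $\pm3$. Hence there are periodic functions $\beta_0,\beta_2$ with
$$\frac{d\beta_0}{d\phi}=\frac{\mathsf g\mathsf A^2}{16}\,b\,e^{-5i\phi},\qquad\frac{d\beta_2}{d\phi}=\frac{\mathsf g\mathsf A^2}{16}\,b\,e^{-i\phi}.$$
We have $\mathcal H(\beta_j\mathcal P_{j,2})=2\frac{d\beta_j}{d\phi}\partial_z\mathcal P_{j,2}$. Therefore
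$$\widetilde{\mathcal U}=\widetilde{\mathcal U}^{(1)}+\omega^{-1}\operatorname{Re}\big(\beta_0\mathcal P_{0,2}+\beta_2\mathcal P_{2,2}\big)$$
has all the required properties, because $\omega\geq n$. ∎

### 7.4. Proof of Proposition 7.1

**Step 1: The approximate solution.** Let $v=v^\parallel+v^\perp$, where
$$v^\parallel=\lambda^{-3}\nabla\big(\partial_Z^{-1}\mathcal U\big),\qquad v^\perp_i=\frac{C'_{i3,33}(\nabla w)}{(1-c^2)\lambda^2}\,\mathcal U\quad(i=1,2),\qquad v^\perp_3=0 .$$
Then $v$ is equivariant, and
$$\nabla v=\lambda^{-1}\mathcal U_Z\,e_3\otimes e_3+O_*(\mu/\lambda^2),\qquad\partial_j\partial_lv_k=\delta_{j3}\delta_{l3}\delta_{k3}\,\mathcal U_{ZZ}+O_*(\mu/\lambda).$$

The following identities hold modulo $O_*(\lambda^{-1}L^Cn\varsigma)$:
$$\mathcal L_0v^\parallel\equiv-\lambda^{-1}\big(2\mathcal U_{tZ}+\omega\Delta_Y\mathcal U\big)e_3,\qquad(\mathcal L_0v^\perp)_i\equiv(1-\delta_{i3})\,C'_{i3,33}(\nabla w)\,\mathcal U_{ZZ},$$
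$$\big(C'(\nabla w)\nabla^2v\big)_i\equiv C'_{i3,33}(\nabla w)\,\mathcal U_{ZZ},\qquad C'(\nabla v)\nabla^2v\equiv\lambda^{-1}\mathsf g\,\mathcal U_Z\mathcal U_{ZZ}\,e_3,$$
$$C'_{33,33}(\nabla w)\,\mathcal U_{ZZ}\equiv\lambda^{-1}\omega\,\mathfrak q(\omega t)|Y|^2\,\mathcal U_{ZZ}.$$
The first uses that $\mathcal L_0=\partial_t^2-\Delta$ on gradients, and that $\omega^2/\lambda\le\omega\mu/\lambda=\varsigma$. The second and third use (7.3). The fourth uses $C'_{i3,33}(e_3\otimes e_3)=\mathsf g\,\delta_{i3}$, which follows from symmetry. The last uses (7.2), the bound $|\nabla^2w|\lesssim L^C\varsigma$, and the decay of $\mathcal U$ for $|Y|\geq L$.

Since $\mathcal N(\bar u)=0$, we have
$$\mathcal N(\bar u+v)=\mathcal L_0v-C'(\nabla w+\nabla v)\nabla^2v+O\Big(\big(|\nabla(\bar u-w)|+|\nabla w|^2+|\nabla v|^2\big)|\nabla^2v|+|\nabla^2\bar u||\nabla v|\Big).$$
By the identities above and (7.5), the first two terms together are $O_*((\lambda n)^{-1})$. By (7.3) and (7.4), the rest is smaller in $L^1L^2$. Thus
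$$\|\mathcal N(\bar u+v)\|_{L^1L^2}\lesssim\rho:=\lambda^{-3/2}\mu^{-1}n^{-1/2}.$$

**Step 2: The exact solution.** Apply Lemma 7.2 to $u^a=\bar u+v$, with $\Lambda=\lambda$ and $\Omega=L^C\omega$. This is allowed because
$$\lambda^2\Omega^{1/2}\rho=L^Cn^{-1/2}\le\lambda^{-\epsilon/4}.$$
We obtain an equivariant solution $u^0=\bar u+v+h$ with
$$\lambda\|\nabla h\|_{L^2L^\infty}+\|\nabla\boldsymbol\partial h\|_{L^2L^\infty}\to0 .\tag{7.7}$$
In particular, $\|\nabla u^0\|_{L^\infty_{t,x}}\to0$.

Its data are those of $w+v$. Since $\mu^{N_*+1}=\lambda^2$, their norm in $H^{N+1}\times H^N$ is at most a constant times
$$L^C\frac\omega\lambda\,\mu^{N-1}+\lambda^{N-3/2}\mu^{-1}n^{1/2}=L^C\mu^{N-N_*}+\lambda^{N-N_*}n^{1/2}.$$
This tends to zero.

**Step 3: The ray.** On the axis, put $\mathfrak f(t,Z)=\lambda(\mathfrak c-1)$. Then (7.1) becomes
$$\dot Z=\mathfrak f,\qquad\frac d{dt}\log\xi_3=-\partial_Z\mathfrak f .$$
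By (7.2), $C'_{33,33}(\nabla w)$ vanishes at $Y=0$, $Z=0$. Hence (1.4), (7.3), (7.4), (7.6) and (7.7) give
$$\mathfrak f-\frac{\mathsf g\mathsf A}2\operatorname{Re}\big(i\,b^{-1}e^{-3i\phi}e^{iZ}\big)\to0\qquad\text{in }L^1\big([0,T];C^1(|Z|\le1)\big).$$

Since $ds=b^2d\phi$, the mean of $b^{-1}e^{-3i\phi}$ over a period in $s$ is
$$\frac{\int_0^{2\pi}b\,e^{-3i\phi}d\phi}{\int_0^{2\pi}b^2\,d\phi}=\frac{1/4}{9/8}=\frac29 .$$
As $\omega\to\infty$, this function of $t$ converges weakly to its mean. The curves $Z(t)$ are equicontinuous while $|Z|\le1$, and every limit solves
$$\dot Z=-\tfrac19\mathsf g\mathsf A\sin Z,\qquad Z(0)=0 .$$
Thus $Z\to0$ uniformly on $[0,T]$, and
$$\log\frac{\xi_3(T)}{\xi_3(0)}\longrightarrow\frac{\mathsf g\mathsf AT}9 .$$
Since $\mathsf g\ne0$, we can choose $\mathsf A$ so that this limit exceeds $\log\mathsf M$. We then take $\lambda$ large. ∎

### 7.5. Proof of Theorem 1.4

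Fix $u^0$ from Proposition 7.1, with $\eta$ replaced by $\min(\eta,\eta_0)/2$. Let $\mathcal L=\partial_t^2-\operatorname{div}(C(\nabla u^0)\nabla\,\cdot\,)$ be the linearized operator. For $y$ in a small interval around $0$, the axial rays $(x_y(t),\xi_y(t))$ with data $(ye_3,e_3)$ satisfy $|\xi_y(T)|>\mathsf M$. We now send a much higher frequency $\Lambda$ along these rays.

We use Gaussian beams [Ra]. The construction applies to $\mathcal L$ because the eigenvalue $a^2$ is simple: composing with the cofactor matrix of the symbol reduces to a scalar principal part, as in [De]. For each $M$, it gives functions
$$h_y=\Lambda^{-1/4}\sum_{j\le j(M)}\Lambda^{-j}r_j(t,x;y)\,e^{i\Lambda\varphi(t,x;y)}$$
with the following properties, uniformly in $y$:

- the amplitudes and the phase are smooth, and $\operatorname{Im}\varphi\gtrsim|x-x_y(t)|^2$ on the support of the amplitudes;
- along the ray, $\varphi$ is real, $\nabla\varphi=\xi_y$ and $\partial_t\varphi=-a$;
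- $\|\mathcal Lh_y\|\lesssim\Lambda^{-M}$, and $\Lambda\|h_y(0)\|\to1$.

Fix $0<\epsilon<(N-2)/4$. At a negligible cost, we cut $h_y$ off to $|x-x_y(t)|\le\Lambda^{-1/2+\epsilon}$. Its Fourier transform is negligible outside the ball $|\xi-\Lambda\xi_y(t)|\le\Lambda^{1/2+2\epsilon}$.

Since $C$ is symmetric, $\operatorname{Im}\int\overline{h_y}\cdot\partial_th_y$ is conserved up to $O(\Lambda^{-M})$. Thus $\Lambda^2a\|h_y\|^2$ is asymptotically constant along the ray. It follows that $\|\partial_th_y(T)\|\ge1/2$ for large $\Lambda$.

The flow $\dot x_3=\mathfrak c$ is a diffeomorphism of the line. We can therefore choose $m\approx\Lambda^{1/2-2\epsilon}$ equally spaced points $y_j$ whose beams have disjoint supports at all times. Set
$$h:=c_2\,\eta\,\Lambda^{-N}m^{-1/2}\operatorname{Re}\sum_{j=1}^mh_{y_j},$$
where $c_2$ is a small absolute constant. The data of $h$ then have norm at most $\eta/2$ in $H^{N+1}\times H^N$. Moreover,
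$$\|\boldsymbol\partial h\|_{L^\infty}\lesssim\Lambda^{1/2+\epsilon-N},\qquad\|\nabla\boldsymbol\partial h\|_{L^\infty}\lesssim\Lambda^{3/2+\epsilon-N},\qquad\|\nabla^2h\|\lesssim\Lambda^{1-N}.$$
Consequently,
$$\|\mathcal N(u^0+h)\|_{L^1L^2}\lesssim\rho:=\Lambda^{3/2+\epsilon-2N}.$$

The quantity $\Lambda^{5/2}\rho=\Lambda^{4+\epsilon-2N}$ is a negative power of $\Lambda$. So Lemma 7.2 applies with $\Omega=\Lambda$. It gives a smooth solution $u$ whose data have norm at most $\eta$, and
$$\|\boldsymbol\partial(u-u^0-h)\|_{L^\infty L^2}\lesssim\rho=o(\Lambda^{-N}).$$

At time $T$, the function $\partial_th$ is concentrated at frequencies $|\xi|\ge\mathsf M\Lambda/2$, where the fixed smooth function $u^0$ is negligible. For large $\Lambda$ we conclude that
$$\|\partial_tu(T)\|_{H^N}\ge(\mathsf M\Lambda/2)^N\big\|\mathbf 1_{|D|\ge\mathsf M\Lambda/2}\,\partial_tu(T)\big\|\ge c_3\,\eta\,\mathsf M^N,$$
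with an absolute constant $c_3>0$. Choosing $\mathsf M$ large at the outset completes the proof. ∎
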